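\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title[Incomplete observers in complete vacuum spacetimes]{Incomplete observers in geodesically complete vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth Ricci-flat Lorentzian metric on $\R^4$ which is geodesically complete, but in which a uniformly accelerated observer leaves the spacetime in finite proper time. The phenomenon found by Geroch in 1968 is therefore compatible with the vacuum Einstein equations. The incomplete observers are dense among the uniformly accelerated ones, and every freely falling observer can reach a curvature singularity using arbitrarily small acceleration and arbitrarily little fuel. We also obtain these properties in a globally hyperbolic five-dimensional spacetime obeying the dominant and strong energy conditions. Both metrics are Eisenhart lifts of complete Newtonian systems in which a weak external force causes escape to infinity in finite time.
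\end{abstract}
\maketitle

\section{Introduction}

The singularity theorems of general relativity detect a singularity through an incomplete geodesic, and a geodesically complete spacetime is commonly called nonsingular. Geroch \cite{Ger} showed in 1968 that this usage is unsafe. He constructed a geodesically complete spacetime containing an inextendible timelike curve of bounded acceleration and finite length, so that a rocket with a finite supply of fuel reaches an edge which no free particle can reach. This is the standard reason for adopting the stronger notion of b-completeness \cite{Sch}, see \cite[\S 8.1]{HE}. Beem \cite{Bee} later gave a globally hyperbolic example. The corresponding distinctions for affine and Cartan connections go back to Clifton \cite{Cli}, and were recently extended by Erickson and McKay \cite{EM}.

No field equation is imposed in any of these examples. They leave open whether the distinction matters for solutions of Einstein's equations: must a geodesically complete spacetime be complete for accelerated observers if it is vacuum, or if it is globally hyperbolic and its matter obeys the energy conditions? Such completeness has been verified for particular geodesically complete geometries, for instance in \cite{ORS}, but we know of no earlier general result or counterexample. The difficulty is that a vacuum metric cannot be altered at will in a small region. Any field which accelerates the rocket also acts on free particles elsewhere, and all of these must survive.

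In this paper we answer both questions in the negative, the first in dimension four (Theorem~\ref{thmvac}) and the second in dimension five (Theorem~\ref{thmdust}). The incomplete curves can be taken to have constant proper acceleration, and such curves are dense. In the terminology of \cite{EM}, these spacetimes are geodesically complete without being exponential-complete, and in particular they are b-incomplete.

We work with Newtonian dynamics realised as geodesic motion on a larger space. The pp-wave metric
\begin{equation}\label{metric}
g=2\,\dd t\,\dd v+|\dd z|^2-2V(t,z)\,\dd t^2,\qquad (t,v,z)\in\R\times\R\times\R^n,
\end{equation}
is the Eisenhart lift \cite{Eis,DBKP} of the potential $V$. Section~\ref{secpre} recalls this and shows that accelerated observers obey
\begin{equation}\label{newton}
\ddot z=-\nabla V(t,z)+f(t),
\end{equation}
where the force $f$ encodes the acceleration independently of $V$. We therefore need a potential for which (\ref{newton}) is complete when $f=0$, but not for a prescribed $f\ne0$. Section~\ref{secred} reduces this to a finite problem, that of letting one forced particle overtake a given compact family of free ones.

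Section~\ref{secvac} solves the finite problem for harmonic potentials on $\R^2$, which give vacuum metrics. A rapidly oscillating harmonic potential repels on average, as in the work of Kapitza \cite{Kap} and in the Paul trap \cite{Pau}, and we use this to make moving walls of Fermi--Ulam type \cite{Ula}. One wall clears the space behind the observer and a second clears the space ahead. Section~\ref{secdust} solves it for attracting Newtonian potentials on $\R^3$ by means of gravitational slingshots, a source of finite-time escape familiar from celestial mechanics \cite{MM,Xia}. Section~\ref{seccon} discusses what remains open.

\section{Preliminaries: observers in a pp-wave}\label{secpre}

A \emph{potential} is a smooth function $V$ on $\R\times\R^n$. Its gradient, Hessian and Laplacian are taken in $z$, subscripts on $V$ denote partial derivatives, and a dot denotes $\dd/\dd t$. A \emph{free solution} is a solution of (\ref{newton}) with $f=0$, and $V$ is \emph{complete} if all maximal free solutions are defined on $\R$.

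\subsection{Curvature and geodesics}

Put $L=\partial_v$, $e_i=\partial/\partial z_i$ and $T=\partial_t+V\partial_v$. The nonzero inner products in this frame are $g(T,L)=g(e_i,e_i)=1$, and the Levi-Civita connection $D$ is
\begin{equation}\label{conn}
DL=0,\qquad De_i=-V_i\,\dd t\otimes L,\qquad DT=\textstyle\sum_iV_i\,\dd t\otimes e_i .
\end{equation}
It follows that
\begin{equation}\label{ricci}
\operatorname{Ric}=(\Delta V)\,\dd t^2
\end{equation}
and that the scalar curvature vanishes. The next lemma is well known \cite{CFS}.

\begin{lemma}\label{lemgeo}
If $V$ is complete then $g$ is geodesically complete.
\end{lemma}
\begin{proof}
The form $\dd t$ is parallel, so $t$ is affine along geodesics. A geodesic on which $t$ is constant is a straight line in $(v,z)$. Any other can be parametrised by $t$. Then $z$ is a free solution, and $v$ is found by integration because $2(\dot v-V)+|\dot z|^2$ is constant.
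\end{proof}

\subsection{Accelerated curves}

We orient time so that $t$ increases along timelike curves, and use $t$ to parametrise them. For such a curve $\gamma$, let $\tau$ be proper time, $U$ the unit velocity and $A=D_UU$ the acceleration, and put
\[ \lambda=\dot\tau>0,\qquad f=\ddot z+\nabla V .\]
Conversely, smooth functions $\lambda>0$ and $f$, an initial point and an initial value of $\dot z$ determine a timelike curve through (\ref{newton}) and $2(\dot v-V)+|\dot z|^2=-\lambda^2$.

\begin{lemma}\label{lemframe}
Along $\gamma$, let $E_i=e_i-\dot z_iL$ and $S=T+\sum_i\dot z_ie_i-\frac12|\dot z|^2L$. The frame $(S,E_i,L)$ has the same inner products as $(T,e_i,L)$, and
\begin{equation}\label{frame}
U=\lambda^{-1}S-\tfrac12\lambda L,\qquad D_{\dot\gamma}S=\textstyle\sum_if_iE_i,\qquad D_{\dot\gamma}E_i=-f_iL,\qquad D_{\dot\gamma}L=0 .
\end{equation}
Moreover
\begin{equation}\label{acc}
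|A|^2=\lambda^{-4}(\dot\lambda^2+|f|^2),\qquad g(R(E_i,U)U,E_j)=\lambda^{-2}V_{ij}.
\end{equation}
\end{lemma}
\begin{proof}
We have $\dot\gamma=S-\frac12\lambda^2L$, and the derivatives in (\ref{frame}) follow from (\ref{conn}). Hence
\[ A=-\lambda^{-3}\dot\lambda S+\lambda^{-2}\textstyle\sum_if_iE_i-\frac12\lambda^{-1}\dot\lambda L,\]
which gives $|A|^2$. By (\ref{conn}), $R(\cdot,\cdot)S=\sum_j(\dd V_j\wedge\dd t)\,E_j$ and $R(\cdot,\cdot)L=0$, which gives the last formula.
\end{proof}

Suppose that $\lambda$ and $f$ are smooth on $\R$ and that a maximal solution of (\ref{newton}) ends at a finite time $t_*$. Then $z$ is unbounded as $t\to t_*$, since otherwise $\ddot z$ would be bounded and the solution would extend. So $\gamma$ has no future endpoint, while its remaining proper time $\int^{t_*}\lambda\,\dd t$ is finite. We call a timelike curve with these two properties \emph{future incomplete}.

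\begin{example}\label{exunif}(Uniform acceleration.)
A timelike curve is \emph{uniformly accelerated} if $A\neq0$ and $D_UA=|A|^2U$. It is determined by its initial point and the initial components of $U$ and $A$ in the frame $(T,e_i,L)$. As $V$ does not appear in (\ref{frame}), the corresponding $\lambda$ and $f$ are those of the curve with the same data in Minkowski space $V=0$. That curve is a hyperbola
\[ c+e^{\alpha\tau}n_+-e^{-\alpha\tau}n_-,\qquad \alpha=|A|,\]
with $n_\pm$ independent future null vectors. Call the data \emph{generic} if neither of $n_\pm$ is parallel to $L$, which is a dense condition. In this case $t$ ranges over all of $\R$ on the hyperbola, and $\dot z$ moves with nonzero speed between the distinct vectors $\dd z(n_\pm)/\dd t(n_\pm)$. So $\lambda$ and $f$ are smooth on $\R$ and $f$ vanishes nowhere.
\end{example}

\section{Reduction to an overtaking problem}\label{secred}

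We write $x=z_1$, and $B_R$ for the closed ball $|z|\le R$. A potential is \emph{supported in} a time interval if it vanishes for $t$ outside a compact subset of that interval.

Let $f:[0,1]\to\R^n$ be smooth, with
\begin{equation}\label{fa}
f_1\ge a>0\quad\text{on }[s_0,1]
\end{equation}
for some $0<s_0<1$, and fix initial data at $t=0$. The solution $\zeta$ of (\ref{newton}) with these data will be called \emph{the observer}, and we put $\xi=\zeta_1$. It depends on the potential. Given a class $\CV$ of potentials, a \emph{stage} is a triple $(V,s,R)$ with $s_0\le s<1$ and $R>0$, such that $V\in\CV$ is supported in $(0,s)$, the observer exists on $[0,s]$, and $|\zeta(s)|>R$.

\begin{definition}\label{defover}
The class $\CV$ has the \emph{overtaking property} if the following holds for all such $f$ and data. For every stage $(V,s,R)$, every compact set $\CK\subset[0,s]\times\R^{2n}$ of initial times, positions and velocities, and every integer $m\ge1$, there is a stage $(V',s',R')$ with $s'>\max(s,1-1/m)$ and $R'>\max(R,m)$ such that
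\begin{enumerate}
\item[(O1)] $V'-V$ has $C^m$ norm less than $1/m$ on $([0,1]\times B_R)\cup([0,s]\times B_m)$;
\item[(O2)] the free solutions for $V'$ with data in $\CK$ exist on $[0,1]$ and satisfy $|z|<R'$ there;
\item[(O3)] $|\Hess V'|>m$ somewhere on the observer's path before time $s'$.
\end{enumerate}
\end{definition}

For the next two propositions, let $\CV$ be a class which contains $0$, is invariant under Euclidean motions of $\R^n$, and has the overtaking property.

\begin{proposition}\label{propslab}
Let $f:[0,1]\to\R^n$ be smooth with $f(1)\ne0$, and fix initial data at $t=0$. There is a complete potential $V$, which vanishes for $t\notin[0,1]$ and is a $C^\infty_{\rm loc}$ limit of elements of $\CV$, such that the observer exists on $[0,1)$ and both $\zeta$ and $\Hess V(t,\zeta)$ are unbounded there.
\end{proposition}
\begin{proof}
After a rotation, (\ref{fa}) holds. After a translation, $(0,s_0,R_0)$ is a stage for some $R_0>0$. Starting from it, apply the overtaking property to $(V^{(k)},s_k,R_k)$ with $\CK_k=[0,s_k]\times B_k\times B_k$ and an integer $m_k\ge 2^k$, to obtain $(V^{(k+1)},s_{k+1},R_{k+1})$.

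By continuous dependence of solutions on the equation, (O2), (O3) and the inequality $|\zeta(s_{k+1})|>R_{k+1}$ hold for every potential which is within some $\varepsilon_k>0$ of $V^{(k+1)}$ in the $C^2$ norm on
\[ ([0,1]\times B_{R_{k+1}})\cup([0,s_{k+1}]\times B_{r_k}),\]
where $r_k$ is a strict bound for $|\zeta|$ on $[0,s_{k+1}]$. We require all later $m_j$, $j>k$, to exceed $r_k$ and $2^j/\varepsilon_k$. Then (O1) shows that $V^{(k)}$ converges in $C^\infty_{\rm loc}(\R\times\R^n)$ to a potential $V$ which has these three properties for every $k$.

As $s_k\to1$ and $R_k\to\infty$, this proves the claims about the observer. Since $V$ vanishes for $t\notin[0,1]$, every maximal free solution is defined at some time in $[0,1)$. It therefore has data in some $\CK_k$, so it exists on $[0,1]$ and hence on $\R$.
\end{proof}

By using many time intervals we can treat countably many observers. We will obtain the following two properties of a spacetime.
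\begin{enumerate}
\item[(S1)] The initial data of future incomplete uniformly accelerated curves are dense in the initial data of all uniformly accelerated curves.
\item[(S2)] For every point $p$, future unit timelike vector $U_p$ and $\varepsilon>0$, there is a future incomplete timelike curve with these initial data such that $|A|\le\varepsilon$, $\int|A|\,\dd\tau\le\varepsilon$, and the tidal operator $R(\cdot,U)U$ on $U^\perp$ has unbounded norm along the curve.
\end{enumerate}

\begin{proposition}\label{propall}
There is a potential $V$ for which $g$ is geodesically complete and satisfies {\rm(S1)} and {\rm(S2)}. It is a locally finite sum of time translates, with disjoint supports, of potentials from Proposition~\ref{propslab}.
\end{proposition}
\begin{proof}
Index a dense sequence of generic data in Example~\ref{exunif} by the odd integers $j>0$. Each gives an initial time $t_j$, data for (\ref{newton}) at that time, and a nowhere vanishing force $f^{(j)}$. For even $j>0$, put $t_j=0$ and let the initial data run through a dense sequence in $\R^{2n}$. Choose $T_j>\max(t_j,0)$ with $T_{j+1}>T_j+1$. For even $j$ put
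\[ f^{(j)}(t)=j^{-1}\chi(t-T_j)\,(1,0,\dots,0),\]
where $\chi$ is smooth, $\chi(t)=0$ for $t\le0$, and $\chi(1)=1$. Let $\zeta^{(j)}$ denote the resulting solutions of (\ref{newton}).

Define $V$ successively on the intervals $[T_j,T_j+1]$, and let it vanish elsewhere. If $\zeta^{(j)}$ survives to time $T_j$, apply Proposition~\ref{propslab} to its state at that time. Otherwise put $V=0$ on this interval. Then $V$ is complete, so $g$ is geodesically complete by Lemma~\ref{lemgeo}. Every $\zeta^{(j)}$ ends at a finite time, and the odd $j$ give (S1).

For even $j$, the solution $\zeta^{(j)}$ is free before $T_j$. It therefore survives to $T_j$, and $\Hess V$ is unbounded along it. Given $(p,U_p)$, let $z$ be the free solution and $\lambda$ the constant belonging to the geodesic with these data, and let $t_p=t(p)$. Along a subsequence of even $j$, the data of $\zeta^{(j)}$ at $t=0$ converge to those of $z$, so $\zeta^{(j)}\to z$ in $C^2[t_p,t_p+1]$. Take a smooth $\theta(t)$ equal to $0$ near $t_p$ and to $1$ for $t\ge t_p+1$. The path $z+\theta(\zeta^{(j)}-z)$ solves (\ref{newton}) on $[t_p,T_j+1)$ with a force which vanishes outside two intervals of length one and tends to $0$ uniformly as $j\to\infty$. Lift it using the same constant $\lambda$. Then (\ref{acc}) gives (S2).
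\end{proof}

The force will distinguish the observer from free particles through the following elementary fact.

\begin{lemma}\label{lemchord}
Suppose $\ddot\xi\ge a$ and $\ddot x=0$ on $[t_1,t_2]$. If $x(t_1)>\xi(t_1)-\frac a2(t_2-t_1)^2$ and $x(t_2)=\xi(t_2)$, then $\dot x(t_2)<\dot\xi(t_2)$.
\end{lemma}
\begin{proof}
Taylor's formula at $t_2$ gives $\xi(t_1)-x(t_1)\ge(t_2-t_1)(\dot x-\dot\xi)(t_2)+\frac a2(t_2-t_1)^2$.
\end{proof}

Below, we say that a potential can be taken \emph{negligible on} $B\subset\R^n$ if, for any given $k$ and $\varepsilon$, it can be chosen with $C^k$ norm less than $\varepsilon$ on $\R\times B$. Adding it then has an arbitrarily small effect on any compact family of solutions which stay in the interior of $B$ while it acts.

\section{Vacuum waves in four dimensions}\label{secvac}

Here $n=2$, we identify $\R^2$ with $\C$, and $\CV$ is the class of potentials which are harmonic in $z$. It is easy to steer an observer which is separated from everything that we wish to leave undisturbed.

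\begin{lemma}\label{lemkick}
Let $B$ be compact and convex, and suppose that $\zeta(s)\notin B$ at some time $s<1$. Let $w\in\R^2$ and $\eta,m>0$. For all small $\delta>0$ there is a harmonic potential, supported in $(s,s+\delta)$ and negligible on $B$, which brings the observer's state at time $s+\delta$ within $\eta$ of $(\zeta(s),w)$, and whose Hessian has norm greater than $m$ somewhere on the observer's path.
\end{lemma}
\begin{proof}
Let $B'$ be a closed disc about $\zeta(s)$ disjoint from $B$. Take $\chi_1,\chi_2\ge0$ supported in $(s,s+\delta)$ with $\int\chi_1=1$ and $\max\chi_2=m$, and put $\beta=w-\dot\zeta(s)$. For the potential
\[ -\chi_1(t)\re(\bar\beta z)+\chi_2(t)\re(z^2),\]
the observer moves a distance $O(\delta)$ and ends with velocity $w+O(\delta)$. For small $\delta$ it thus stays in the interior of $B'$, and the claims about it hold. By Runge's theorem there are polynomials arbitrarily close to $z$ and to $z^2$ on a neighbourhood of $B'$, and to $0$ on a neighbourhood of $B$. Substitute them for $z$ and $z^2$, and use Cauchy's estimates for the derivatives.
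\end{proof}

\subsection{Oscillating walls}

Let $h(t,z)$ be smooth, holomorphic in $z$, and supported in $(0,1)$. For a large integer $N$ and a base point $z_0$, put
\[ F_N=\int_{z_0}^zh(t,z')^N\dd z',\qquad \omega=N^3,\qquad P_N=\sqrt2\,\omega\cos(\omega t)\re F_N .\]
This is a harmonic potential. If $B$ is compact and convex, $z_0\in B$, and $|h|<1$ on $\R\times B$, then each derivative of $P_N$ is exponentially small in $N$ on $\R\times B$. So $P_N$ is negligible on $B$ as $N\to\infty$. Let
\[ G=\nabla\re F_N=\overline{h^N},\qquad W=\tfrac12|G|^2=\tfrac12|h|^{2N}.\]
The Jacobian matrix $G'$ of $G$ is symmetric, so $G'G=\nabla W$. Let $V$ be another potential, independent of $N$. In terms of $q=\dot z+\sqrt2\sin(\omega t)G$, the free solutions for $V+P_N$ obey
\begin{equation}\label{zq}
\begin{aligned}
\dot z&=q-\sqrt2\sin(\omega t)\,G,\\
\dot q&=-\nabla(V+W)+\sqrt2\sin(\omega t)(\partial_tG+G'q)+\cos(2\omega t)\nabla W .
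\end{aligned}
\end{equation}
Omitting the oscillating terms leaves the vector field
\[ \CL=\partial_t+q\cdot\partial_z-\nabla(V+W)\cdot\partial_q ,\]
which describes motion with a steep wall at $|h|=1$.

\begin{lemma}\label{lemav}
Fix $M\ge1$ and $w\in\R^2$, and let $\Phi$ be one of the functions $x$, $q_1$ and $H_w=\frac12|q+w|^2+W$. If a solution of (\ref{zq}) satisfies $|z|,|q|,|G|\le M$ on $[t_1,t_2]\subset[0,1]$, then
\[ \Phi\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\CL\Phi\,\dd t+O(1/N),\]
uniformly in the solution and the interval.
\end{lemma}
\begin{proof}
We have $\dot\Phi=\CL\Phi+\sqrt2\sin(\omega t)\Psi_1+\cos(2\omega t)\Psi_2$, where
\[ \Psi_1=-G\cdot\partial_z\Phi+(\partial_tG+G'q)\cdot\partial_q\Phi,\qquad\Psi_2=\nabla W\cdot\partial_q\Phi .\]
Where $|z|\le M$ and $|h|^N\le M$, the derivatives of $G$ and $W$ of order $j\le2$ in $(t,z)$ are $O(N^j)$. Hence along the solution $\dot z=O(1)$, $\dot q=O(N)$, $\Psi_i=O(N)$ and $\dot\Psi_i=O(N^2)$. On integrating by parts, the oscillating terms contribute $O(N^2/\omega)$.
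\end{proof}

A bound on $H_w$ bounds $q$ and $G$, hence $\dot z$ by (\ref{zq}), and hence $z$ when the initial data are bounded. Suppose that the lemma yields a bound on $H_w$ which is independent of $M$, for all $N$ large in terms of $M$. We can then take $M$ larger than the resulting bounds on $z,q,G$, and the solution never leaves the region where the lemma applies. In particular it exists up to $t=1$. We use this continuity argument in both of the following proofs.

\begin{lemma}\label{lembar}
Let $V$ be supported in $(0,s)$, where $s\le1$, let $\CK\subset[0,1]\times\R^4$ be compact and let $R>0$. There is a harmonic potential $P$, supported in $(0,s)$ and negligible on $B_R$, such that the free solutions for $V+P$ with data in $\CK$ exist for all time.
\end{lemma}
\begin{proof}
Let $V$ vanish for $t$ outside $[t_-,t_+]\subset(0,s)$. Choose $r>R+1$ such that $r>|z|+|\dot z|+2$ for all data in $\CK$. Let $\rho(t)\ge0$ be supported in $(0,s)$, equal to $1/r$ on $[t_-,t_+]$ and monotone on each side of this interval. Take $h=\rho(t)z$, $z_0=0$ and $P=P_N$, which is negligible on $B_{r-1}$.

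We follow a solution forwards from its initial time $t_0$, the backward direction being symmetric. Put $t_1=\max(t_0,t_-)$. For large $N$, the solution stays in $B_{r-1}$ up to $t_1$, and $H_0(t_1)$ is bounded by a constant $c$ depending only on $\CK$. For $t\ge t_1$ we have $\partial_tW\le0$, so
\[ \CL H_0=\partial_tW-q\cdot\nabla V\le|q|\,|\nabla V| .\]
On $[t_-,t_+]$, the bound $|G|\le M$ implies $|z|\le rM^{1/N}\le2r$ for large $N$. After $t_+$ we have $V=0$. So $|\nabla V|\le\Lambda$ along the solution, with $\Lambda$ independent of $M$ and $N$. Lemma~\ref{lemav} gives $H_0(t)\le c+1+\Lambda\int_{t_1}^t(1+H_0)$ for large $N$. Gronwall's inequality and the continuity argument finish the proof.
\end{proof}

Next we use a straight wall, which comes in from $x=+\infty$ as far as $x=b$ and then withdraws.

\begin{lemma}\label{lemsweep}
Let $C\subset\R^4$ be a compact set of states at time $s>0$. Let $b\in\R$, $\eta>0$ and $0<\delta<1-s$, and let $B\subset\{x<b\}$ be compact. There is a harmonic potential, supported in $(s,s+\delta)$ and negligible on $B$, for which every free solution starting in $C$ exists on $[s,1]$ and satisfies the following for $s+\delta\le t\le1$, where $\nu=\dot x(s)$:
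\begin{enumerate}
\item $x(t)\le x(s)+\nu\,(t-s)+\eta$;
\item $x(t)\le b+\max(\nu,0)\,(t-s)+\eta$;
\item $x(t)\le b+\eta$ if $x(s)\ge b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $t_*=s+\delta/2$. Let $\rho(t)\ge0$ be supported in $(s,s+\delta)$ and monotone on each side of $t_*$, with $\rho(t_*)=e^{-b}$. Take $h=\rho(t)e^z$, $z_0\in B$ and $V=0$. Then $P_N$ is negligible on the convex hull of $B$.

Choose $X>b$ such that the straight motions starting in $C$ satisfy $x\le X-2$ on $[s,1]$, and let $t_1$ be the first time at which $\rho=e^{-X}$. For $t\le t_1$ and $x\le X-1$ we have $|h|\le e^{-1}$. So for large $N$ the solutions are close to these straight motions up to $t_1$, with $G$ small along them. There is $c>0$ such that $\dot\rho\le c\rho$ for all $t\ge t_1$. Since $W=\frac12\rho^{2N}e^{2Nx}$, the choice $w=(c,0)$ gives
\[ \CL H_w=\partial_tW-c\,\partial_xW\le0\qquad(t\ge t_1).\]
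By the continuity argument, the solutions exist on $[s,1]$ and Lemma~\ref{lemav} applies there with a fixed $M$.

Now $\CL q_1=-\partial_xW\le0$ and $\CL x=q_1$. So, up to errors $O(1/N)$, the function $q_1$ is nonincreasing and $x$ is its integral. As $q_1(s)=\nu$, this gives (1). The bound $|G|\le M$ at $t_*$ says that $x(t_*)\le b+O(1/N)$, and (2) follows. If $x(s)\ge b$ then $\int_s^{t_*}q_1\,\dd t\le O(1/N)$. Hence $q_1\le O(1/N)$ after $t_*$, which gives (3).
\end{proof}

Replacing $z$ by $-z$ gives the same statement for a wall coming from the left.

\subsection{Overtaking between two walls}

\begin{proposition}\label{propvac}
The harmonic potentials on $\R\times\R^2$ have the overtaking property.
\end{proposition}
\begin{proof}
Let $(V,s,R)$, $\CK$ and $m$ be given. We add finitely many potentials to $V$. Each is negligible on $B_R$, and each is either supported after time $s$ or negligible on $B_m$, so (O1) can be arranged. At each step, $\zeta$ and $\xi$ refer to the potential built so far.

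\emph{Preparation.} Apply Lemma~\ref{lemkick} with $B=B_R$ to send the observer quickly into the half-plane $x<-R$, and again to give it a large velocity in the positive $x$ direction. We obtain times $s<s_1<s_2<1$ such that the potential is supported in $(0,s_1)$ and
\begin{equation}\label{prep}
\xi(s_1)<-R,\qquad\dot\xi>0\ \text{ on }[s_1,1],\qquad\xi(s_2)>R .
\end{equation}
Now use Lemma~\ref{lembar} to add a potential supported in $(0,s_1)$, negligible on a disc containing $B_R$, $B_m$ and a neighbourhood of the observer's path. Then (\ref{prep}) persists, and the free solutions with data in $\CK$ exist for all time. We call them \emph{the particles}. Their states at any given time form a compact set.

\emph{The wall behind the observer.} Apply Lemma~\ref{lemsweep} from the left at time $s_1$, with $b=\xi(s_1)-\eta$. The half-plane $x>b$ contains $B_R$ and the observer's subsequent path, so the potential can be taken negligible on both. By part (2) of the lemma, every particle satisfies
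\[ x(s_1+\delta)\ge\xi(s_1+\delta)-2\eta-O(\delta).\]
For small $\eta$ and $\delta$, Lemma~\ref{lemchord} applies on $[s_1+\delta,s_2]$. It shows that every particle with $x(s_2)=\xi(s_2)$ has $\dot x(s_2)<\dot\xi(s_2)$. Fix this wall and put $\xi_*=\xi(s_2)$. By compactness there are $d>0$ and $0<\nu_*<\dot\xi(s_2)$ such that, for every particle,
\begin{equation}\label{slow}
|x(s_2)-\xi_*|\le d\quad\Longrightarrow\quad\dot x(s_2)\le\nu_* .
\end{equation}

\emph{The wall ahead of the observer.} Let $\Lambda$ bound the speeds of the particles at time $s_2$. Choose $\sigma>0$ with $\Lambda\sigma\le d$ and $s_3=s_2+\sigma<1$. Then choose a new $\eta$ with
\[ 0<\eta<d,\qquad3\eta<(\dot\xi(s_2)-\nu_*)\sigma .\]
Apply Lemma~\ref{lemsweep} from the right at time $s_2$, with $b=\xi_*+\eta>R$ and with $\delta<\sigma$ so small that the observer stays in $x<b$ on $[s_2,s_2+\delta]$. Take the potential negligible on $B_R$ and near this part of the observer's path. Since $f_1>0$, we can then ensure that
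\[ \xi(s_3)\ge\xi_*+\dot\xi(s_2)\sigma-\eta .\]
On the other hand, every particle satisfies
\[ x(s_3)\le\xi_*+\nu_*\sigma+2\eta .\]
Indeed, this follows from part (1) of the lemma if $x(s_2)<\xi_*-d$, from part (2) and (\ref{slow}) if $|x(s_2)-\xi_*|\le d$, and from part (3) if $x(s_2)>\xi_*+d$. By the choice of $\eta$, there is $X>R$ such that at time $s_3$ the observer lies in $x>X$ and all particles lie in $x<X$.

\emph{Escape.} Choose $R'>\max(R,m)$ such that all particles satisfy $|z|<R'$ on $[0,1]$, and choose $s'<1$ larger than $s_3$ and $1-1/m$. The convex set $B=B_{R'}\cap\{x\le X\}$ contains $B_R$ and does not contain $\zeta(s_3)$. The particles stay in its interior for a short time after $s_3$. So Lemma~\ref{lemkick} can give the observer any velocity while preserving (O2), and it also gives (O3). For a large enough velocity, $|\zeta(s')|>R'$.
\end{proof}

\begin{theorem}\label{thmvac}
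There is a smooth Ricci-flat Lorentzian metric on $\R^4$ which is geodesically complete and satisfies {\rm(S1)} and {\rm(S2)}.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{propall} to the class in Proposition~\ref{propvac}. The resulting potential is harmonic in $z$, so (\ref{metric}) is Ricci-flat by (\ref{ricci}).
\end{proof}

\section{Globally hyperbolic waves with positive energy}\label{secdust}

We now take $n=3$, and let $\CV$ be the class of potentials with $V\le0$, $\Delta V\ge0$ and $\nabla V$ bounded. These are all complete. In place of walls we use a small attracting body which passes close to the observer at high speed.

\begin{lemma}\label{lemsling}
Let $C$ be a compact set of states at time $s<1$. Let $w,w'\in\R^3$ be orthogonal, with $|w|=|w'|>2$ and $|w|>|\dot z-\dot\zeta(s)|+2$ on $C$, and put $u=\dot\zeta(s)+w$. Given $\eta,m>0$, there are $\delta\in(0,\eta)$ and $V\in\CV$, supported in $(s,s+\delta)$ and negligible on $|z-\zeta(s)|\ge\eta$, such that
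\begin{enumerate}
\item the observer and the free solutions starting in $C$ move by at most $\eta$ during $[s,s+\delta]$;
\item for these free solutions, the values of $|\dot z-u|$ at $s$ and $s+\delta$ differ by at most $\eta$;
\item $|\dot\zeta(s+\delta)-u-w'|\le\eta$, and $|\Hess V|>m$ somewhere on the observer's path.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $5\eta\max|f|\le1$. Let $\phi$ be the convolution of $-1/|y|$ with a smooth radial probability density supported in $|y|\le1/4$. Then $\Delta\phi\ge0$, and $\phi=-1/r$ for $r=|y|\ge1/4$. Since $r^2\phi'$ is nondecreasing, $\phi\le-r\phi'$, and hence $2\phi+r\phi'\le0$.

Let $\zeta^0$ be the motion of the observer when no potential is added, and put $t_*=s+\delta/2$. Let $0\le\chi\le1$ be supported in $(s,s+\delta)$ and equal to $1$ for $|t-t_*|\le\delta/4$. Define
\[ c(t)=\zeta^0(t)+(t-t_*)w+\ell\,\frac{w'}{|w|},\qquad V=\chi(t)\,|w|^2\,\phi\Big(\frac{z-c(t)}{\ell}\Big).\]
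We first choose $\delta$ small and then let $\ell\to0$. The centre $c$ stays within $\eta/2$ of $\zeta(s)$, and $V=-\chi|w|^2\ell/|z-c|$ away from it, so $V$ is negligible where stated. This also proves (1) and (2) for solutions starting further than $3\eta$ from $\zeta(s)$.

For the other solutions, $y=z-c$ obeys $\ddot y=-\nabla V+f_*$, where $f_*=0$ for the observer and $f_*=-f$ for free solutions. The energy $H=\frac12|\dot y|^2+V$ has $H(s)\ge2$, and
\[ \dot H=\dot\chi\,|w|^2\phi(y/\ell)+f_*\cdot\dot y,\qquad \frac{\dd^2}{\dd t^2}\frac{|y|^2}2=2H-(2V+y\cdot\nabla V)+f_*\cdot y .\]
Consider an initial interval on which $|H-H(s)|\le1$. On it the speed is bounded independently of $\delta$ and $\ell$, so for small $\delta$ the displacement is at most $\eta$ and $|y|\le5\eta$. The second identity then gives $\dd^2|y|^2/\dd t^2\ge2$. Hence $|y(t)|\ge|t-t'|$, where $t'$ minimises $|y|$ on the interval. As $|\phi|=O(1/(1+r))$, we get $\int|\phi(y/\ell)|\,\dd t=O(\ell\log(1/\ell))$. So $|H-H(s)|\le O(\delta)+o(1)$ as $\ell\to0$. The interval can therefore be taken to be all of $[s,s+\delta]$, which proves (1) and (2).

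For the observer, the force on $y$ is central, and the angular momentum has constant size $\ell|w|$. Before $t_*-\delta/4$ the force is $O(\ell)$, so at that time $y=\delta w/4+O(\ell)$ and $\dot y=-w+O(\ell)$. The Kepler hyperbola with these data and attracting mass $|w|^2\ell$ has eccentricity $\sqrt2+o(1)$ and pericentre distance $(\sqrt2-1+o(1))\ell>\ell/4$. So $y$ follows it exactly while $|t-t_*|\le\delta/4$. Its turning angle tends to $\pi/2$, and the deflection is towards $w'$. Afterwards the force is again $O(\ell)$, so $\dot y(s+\delta)\to w'$. At pericentre the Hessian is of order $|w|^2/\ell^2$. This proves (3).
\end{proof}

\begin{proposition}\label{propdust}
The class $\CV$ has the overtaking property.
\end{proposition}
\begin{proof}
Given $(V,s,R)$, $\CK$ and $m$, we again call the free solutions with data in $\CK$ the particles. We apply Lemma~\ref{lemsling} three times. Each time the observer is outside $B_R$, which allows (O1). Each time we choose $|w|$ large first and $\eta$ small afterwards. Particles which start further than $3\eta$ from the observer are called \emph{far}. Their velocities change arbitrarily little, whereas that of the observer changes by approximately $w+w'$.

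Fix $s_1\in(s,1)$ and apply the lemma at time $s$. For large $|w|$, the observer at time $s_1$ lies outside a ball containing $B_R$ and all far particles. Every other particle is within $5\eta$ of the observer at time $s+\delta$. By Lemma~\ref{lemchord}, for small $\eta$, a particle with $z(s_1)=\zeta(s_1)$ has $\dot x(s_1)<\dot\xi(s_1)$. By compactness there are $d,\mu>0$ such that
\[ |z(s_1)-\zeta(s_1)|\le d\quad\Longrightarrow\quad\dot x(s_1)\le\dot\xi(s_1)-\mu .\]

Choose $\sigma>0$ with $\sigma\max|f|\le\mu/2$ and $s_2=s_1+\sigma<1$. Apply the lemma at time $s_1$, with $w$ in the negative $x$ direction and $3\eta\le d$. For large $|w|$, a particle which is not far has
\[ |\dot z-u|=|w|+\dot x-\dot\xi+O(1/|w|)\le|w|-\mu/2\]
at time $s_1$. At time $s_2$ its distance from the point $\zeta(s_1)+\sigma u$ is therefore at most $\sigma(|w|-\mu/2)+o(1)$ as $\eta\to0$. The distance of the observer from this point is at least $\sigma(|w|-\mu/4)-o(1)$. As before, the observer is also outside a ball containing $B_R$ and all far particles. So for small $\eta$ it is at positive distance from $B_R$ and from all particles at time $s_2$.

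Finally, choose $R'>\max(R,m)$ such that the particles satisfy $|z|<R'$ on $[0,1]$, and $s'<1$ larger than $s_2$ and $1-1/m$. Apply the lemma at time $s_2$ with $\eta$ so small that all particles are far. This preserves (O2), gives (O3), and gives $|\zeta(s')|>R'$ for large $|w|$.
\end{proof}

\begin{theorem}\label{thmdust}
There is a smooth globally hyperbolic Lorentzian metric on $\R^5$ which obeys the dominant and strong energy conditions, is geodesically complete, and satisfies {\rm(S1)} and {\rm(S2)}.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{propall} to the class in Proposition~\ref{propdust}. The resulting potential has $V\le0$ and $\Delta V\ge0$. By (\ref{ricci}), its Ricci and Einstein tensors both equal $(\Delta V)\,\dd t^2$. This is null dust of nonnegative density, which obeys both energy conditions. Since $V\le0$, every causal vector of $g$ is causal for the Minkowski metric $2\,\dd t\,\dd v+|\dd z|^2$. So every inextendible causal curve meets the hyperplane $t=v$ exactly once, and this hyperplane is a Cauchy surface.
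\end{proof}

\section{Concluding remarks}\label{seccon}

Our spacetimes admit no smooth proper extension, being geodesically complete, and by (S2) the singularities that their observers reach involve unbounded tidal forces. The construction used nothing about the force except that it is nonzero at the final time. It applies equally to a charged test particle in the parallel Maxwell field $\dd t\wedge\dd x$, for which $\lambda$ and $f$ are constant and $f\ne0$.

For a plane wave, equation (\ref{newton}) is linear and no solution escapes. The metric of Theorem~\ref{thmvac} is thus, incidentally, a complete vacuum pp-wave which is not plane. Ehlers and Kundt \cite{EK} expected that there are none, and Flores and Sánchez \cite{FS} proved this under a polynomial growth assumption, which our potential does not satisfy. Completeness alone requires only repeated use of Lemma~\ref{lembar}. The rest of the construction is what allows the observer to escape.

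We have not obtained an example which is both vacuum and globally hyperbolic, nor a globally hyperbolic example with the energy conditions in dimension four. The method of Section~\ref{secdust} fails there because a subharmonic function on $\R^2$ which is bounded above is constant. Our metrics are also smooth rather than analytic. Whether geodesic completeness implies completeness of accelerated observers for vacuum developments of asymptotically flat initial data is left open.

\end{document}
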